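\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Gc}{\mathcal G}
\newcommand{\y}{\mathbf y}
\newcommand{\f}{\mathbf f}
\newcommand{\w}{\mathbf w}
\newcommand{\rr}{\mathbf r}

\begin{document}

\title[Instability of radiative equilibria in 3D]{Nonlinear instability of radiative equilibria in the free boundary problem of the full compressible Navier-Stokes-Poisson equations in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

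\begin{abstract}
We prove that the equilibria of a viscous, heat-conducting gaseous star, with density and temperature vanishing on the free surface, are nonlinearly unstable in three dimensions. The only hypothesis is $\alpha\lambda<2\mu$, where $\mu,\lambda$ are the Lam\'e viscosities and the density vanishes like the $\alpha$-th power of the distance to the surface. The mass, the radius, the adiabatic exponent and the size of the viscosity are arbitrary, and the star may satisfy Schwarzschild's stability criterion. Every spherical harmonic of large degree $\ell$ gives a growing mode with rate comparable to $\ell^{-\alpha-1}$, and an exact solution which leaves the star while its surface takes that shape. We also construct global solutions without spherical symmetry whose entropy is bounded uniformly in space and time.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the stability of a viscous, heat-conducting gaseous star in vacuum. Its motion is governed by
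\begin{equation}\label{FNS}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho u)=0 &&\text{in }\Omega(t),\\
&\rho(u_t+u\cdot\nabla u)+\nabla p+\rho\nabla\psi=\dv\Sb &&\text{in }\Omega(t),\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+p\dv u=\Sb:\nabla u+\kappa\Delta\theta+\rho\,\epsilon(\rho,\theta) &&\text{in }\Omega(t),\\
&\Delta\psi=4\pi G\rho,\quad \psi(\infty)=0 &&\text{in }\R^3,\\
&\rho=\theta=0,\quad (\Sb-p\mathbb I_3)\mathbf n=0,\quad \mathcal V=u\cdot\mathbf n &&\text{on }\Gamma(t)=\partial\Omega(t).
\end{aligned}
\right.
\end{equation}
The density $\rho$ and the temperature $\theta$ are positive in $\Omega(t)$. The velocity is $u$ and the gravitational potential is $\psi$. The surface has outer normal $\mathbf n$ and normal speed $\mathcal V$. The constitutive laws are
\[
\Sb=\Sb[u]=\mu(\nabla u+\nabla u^{\intercal})+\lambda\dv u\,\mathbb I_3,\qquad p=R\rho\theta,\qquad \epsilon(\rho,\theta)=\epsilon_*\rho^{b_1}\theta^{b_2},
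\]
where $\epsilon$ is the rate of energy generation. The constants $\mu,\kappa,R,c_v,G,\epsilon_*$ are positive, $2\mu+3\lambda\ge0$, and $b_1,b_2\ge0$. The adiabatic exponent is $\gamma=1+R/c_v$ and the entropy is $S=c_v\log(\theta\rho^{1-\gamma})$.

One reason to study this free boundary problem is that the Cauchy problem does not describe a compactly supported gas with bounded entropy. Smooth solutions of that kind blow up (Xin \cite{Xin}), and in the usual Sobolev classes they may fail to exist for any positive time (Li, Wang and Xin \cite{LWX}). Liu \cite{Liu} introduced \eqref{FNS}, with constant $\epsilon$, as a model of radiative stars. He classified its equilibria and proved local well-posedness in spherical symmetry. Liu and Yuan \cite{LY} removed the symmetry assumption for the system without gravity and heat source, with boundary behavior modeled on these equilibria, and showed that bounded entropy persists for a short time; see also \cite{LY2}. The question behind this local theory is what happens near an equilibrium over long times.

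For barotropic stars this question has been studied extensively. The local theory of the physical vacuum boundary is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}, and to Jang \cite{Jang} for radial viscous stars. Under radial perturbations, viscous Lane-Emden stars are unstable for $6/5<\gamma<4/3$ (Jang and Tice \cite{JT}) and asymptotically stable for $4/3<\gamma<2$ (Luo, Xin and Zeng \cite{LXZ}). Cheng, Lin and Wang treated general pressure laws in \cite{CLW1}. Very recently they proved axisymmetric stability of slowly rotating viscous stars \cite{CLW2} and constructed unstable manifolds \cite{CLW3}. In the barotropic theory the growing modes are finite in number and are counted by the Morse index of the energy. At a static spherical star, all growing axisymmetric modes are radial \cite{CLW3}.

Less is known for non-isentropic flows. Hong, Luo and Zhu \cite{HLZ} proved radial stability for a simplified system. Without heat conduction, Schwarzschild's criterion plays the central role; see Jiang \cite{Jiang} for a viscous gas in a container and Lin, Wang and Zhu \cite{LWZ} for inviscid stars. For \eqref{FNS} with $\gamma=4/3$ and $2\mu+3\lambda=0$, the equilibria of \cite{Liu} can be dilated at constant speed, and Liu \cite{Liu2} proved the radial stability of fast dilations. Outside this special case, to our knowledge, the stability of the equilibria has remained open.

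We show that they are unstable, for a reason that cannot be seen in spherical symmetry. Suppose that the density vanishes like the $\alpha$-th power of the distance to the surface and that $\alpha\lambda<2\mu$. Then the surface is nonlinearly unstable to \emph{every} spherical harmonic of sufficiently high degree. In particular there are infinitely many growing modes. Neither $\gamma>4/3$, nor Schwarzschild's criterion, nor large viscosity removes them.

An equilibrium of \eqref{FNS} carries a heat flux, and the linearized problem is not self-adjoint, so we do not use a variational construction. At high degree the problem reduces to a system of ordinary differential equations in the depth, with a scaled growth rate $Z$ as parameter. We attach a sign to each $Z$ and show that the signs for small and large $Z$ differ. This is a form of the parity argument for Evans functions \cite{GZ}. The main work is at $Z=0$, where the system is singular. There we use a Hankel transform in dimension $\alpha+4$ to turn a fourth order equation into a second order equation with a maximum principle. We also use the positivity of $2\times2$ minors, a device from the theory of totally positive systems \cite{Schwarz}. A boundary layer estimate connects $Z=0$ to small $Z>0$ and produces the factor $2\mu-\alpha\lambda$. The nonlinear solutions come from the classical Lyapunov-Perron idea, carried out in a Wiener algebra in time. We use the Lagrangian formulation of \cite{LY}, with the gravitational force written as in \cite{CLW3}.

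Section 2 states the results. Section 3 collects inequalities, the linearized equations and a shooting lemma. The growing modes are constructed in Section 4 and the nonlinear solutions in Section 5.

\section{Results}

\subsection{Lagrangian formulation}

Let $\Omega$ be a ball centered at the origin, with boundary $\Gamma$ and a reference density $\rho_0$. Let $\eta(\cdot,t):\Omega\to\Omega(t)$ satisfy $\eta_t=u\circ\eta$. We do not require $\eta(\cdot,0)$ to be the identity, so the initial domain and density may be perturbed. Put
\[
A=[\nabla\eta]^{-1},\qquad J=\det\nabla\eta,\qquad a=JA,\qquad v=\eta_t,\qquad \Theta=\theta\circ\eta .
\]
We write $F_{,k}=\partial F/\partial x_k$ and sum over repeated indices. With $\rho\circ\eta=\rho_0/J$ and the Piola identity $a^k_{i,k}=0$, the system \eqref{FNS} becomes
\begin{equation}\label{Lag}
\left\{
\begin{aligned}
&\rho_0v^i_t+(R\rho_0\Theta A^k_i)_{,k}+\rho_0\Gc^i[\eta]=(a^k_j\Sb^{ij}_\eta[v])_{,k},\\
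&c_v\rho_0\Theta_t+R\rho_0\Theta A^k_iv^i_{,k}=\Sb^{ij}_\eta[v]a^k_jv^i_{,k}+\kappa(a^k_iA^l_i\Theta_{,l})_{,k}+\rho_0\,\epsilon(\rho_0/J,\Theta),\\
&\Theta=0,\qquad a^k_j\Sb^{ij}_\eta[v]x_k=0\qquad\text{on }\Gamma,
\end{aligned}
\right.
\end{equation}
where $\Sb^{ij}_\eta[v]=\mu(A^k_jv^i_{,k}+A^k_iv^j_{,k})+\lambda A^k_lv^l_{,k}\delta^{ij}$ and
\[
\Gc[\eta](x)=G\int_\Omega\frac{\eta(x)-\eta(y)}{|\eta(x)-\eta(y)|^3}\,\rho_0(y)\,dy .
\]

\subsection{The reference state}

\begin{Def}
A \emph{radiative equilibrium} is a pair of radial functions $\rho_0\in C(\overline\Omega)\cap C^1(\Omega)$, $\theta_0\in C^2(\overline\Omega)$, positive in $\Omega$ and zero on $\Gamma$, such that
\begin{equation}\label{equil}
\nabla p_0=-\rho_0\nabla\psi_0,\qquad -\kappa\Delta\theta_0=\rho_0\epsilon_0 .
\end{equation}
Here $p_0=R\rho_0\theta_0$, $\epsilon_0=\epsilon(\rho_0,\theta_0)$, and $\psi_0$ is the potential of $\rho_0$.
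\end{Def}

Choose the unit of length so that $\Omega$ is the unit ball, and write $r=|x|$, $\omega=x/r$, $d=1-r$. By \eqref{equil}, $\theta_*:=-\partial_r\theta_0(1)>0$. Thus $\theta_0/d$ is positive and Lipschitz on $[0,1]$. The function $\partial_r\psi_0$ is Lipschitz as well, so
\[
\partial_r\log p_0=-\frac{\partial_r\psi_0}{R\theta_0}=-\frac{\alpha+1}{d}+O(1),\qquad \alpha+1:=\frac{\partial_r\psi_0(1)}{R\theta_*}.
\]
It follows that
\begin{equation}\label{profile}
\theta_0/d,\quad p_0/d^{\alpha+1},\quad \rho_0/d^\alpha\quad\text{are positive Lipschitz functions of }r\in[0,1].
\end{equation}
Since $\rho_0$ vanishes on $\Gamma$, we have $\alpha>0$. Set $p_*=\lim_{r\to1}p_0/d^{\alpha+1}$.

If $b_1=b_2=0$, then $\alpha=4\pi G\kappa/(R\epsilon_*)-1$. In this case Liu \cite{Liu} proved that equilibria exist exactly when $0<\alpha<5$. They are the Lane-Emden polytropes $\rho_0=K\theta_0^\alpha$, of arbitrary mass and radius.

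\subsection{Main theorems}

Put $\xi=\eta-x$ and $\vartheta=\Theta-\theta_0$. We measure the perturbation by
\[
E(\xi,\vartheta)(t)=\|(\xi,\xi_t,\vartheta)(t)\|_{W^{2,6}}+\|(\xi_{tt},\vartheta_t)(t)\|_{H^1}.
\]
A \emph{strong solution} on an interval $I$ is a solution of \eqref{Lag} with
\[
\xi\in C^1(I;W^{2,6})\cap C^2(I;H^1),\qquad \vartheta\in C(I;W^{2,6})\cap C^1(I;H^1_0),
\]
and $|\nabla\xi|+|\vartheta/\theta_0|\le c_*$, where $c_*\in(0,1/2)$ is a small constant fixed in Section 3.1. Then $\eta(\cdot,t)$ is a $C^1$ diffeomorphism and defines a solution of \eqref{FNS}. Strong solutions are determined by their initial data (Lemma \ref{unique}).

We write $F\lesssim F'$ for $F\le CF'$. The constant may depend on the equilibrium and the coefficients and, once a mode has been fixed, on that mode.

\begin{Thm}\label{main}
Let $(\rho_0,\theta_0)$ be any radiative equilibrium, and assume that
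\begin{equation}\label{cond}
\alpha\lambda<2\mu .
\end{equation}
There exist $\ell_0\ge2$, $C>1$ and numbers $z_\ell$ with
\begin{equation}\label{rate}
C^{-1}\ell^{-\alpha-1}\le z_\ell\le C\ell^{-\alpha-1}\qquad(\ell\ge\ell_0),
\end{equation}
such that the following holds for every real spherical harmonic $Y\neq0$ of degree $\ell\ge\ell_0$.
\begin{enumerate}
\item The linearization of \eqref{Lag} has a solution $e^{z_\ell t}(\xi_Y,\vartheta_Y)$ with $\xi_Y,\vartheta_Y\in W^{2,6}$ and $\xi_Y\cdot\omega=Y$ on $\Gamma$.
\item The system \eqref{Lag} has a strong solution on a half-line $(-\infty,t_0]$ with
\[
E\big(\xi-e^{z_\ell t}\xi_Y,\ \vartheta-e^{z_\ell t}\vartheta_Y\big)(t)\lesssim e^{3z_\ell t/2}.
\]
\item There is $\delta_0>0$ such that, for every $\delta\in(0,\delta_0)$, there is a strong solution on $[0,t_\delta]$, where $t_\delta=z_\ell^{-1}\log(1/\delta)+O(1)$, satisfying
\[
E(\xi,\vartheta)(0)\le\delta,\qquad \inf_{y_0\in\R^3,\ r_0>0}\ \sup_{y\in\Gamma(t_\delta)}\big||y-y_0|-r_0\big|\ge\delta_0 .
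\]
It has the mass of the equilibrium, and zero momentum and angular momentum.
\end{enumerate}
\end{Thm}

Thus an arbitrarily small perturbation moves the surface a fixed distance away from every sphere. The same construction, run in the other time direction, gives global solutions.

\begin{Thm}\label{global}
Let $(\rho_0,\theta_0)$ be any radiative equilibrium; \eqref{cond} is not assumed. For every real spherical harmonic $Y\ne0$ of sufficiently large degree, there are $z<0$, a nonzero field $\xi^Y=r\phi(r)\,\omega\times\nabla_\Gamma Y$ and a strong solution on a half-line $[t_0,\infty)$ such that
\[
E\big(\xi-e^{zt}\xi^Y,\vartheta\big)(t)\lesssim e^{3zt/2}.
\]
This solution is not spherically symmetric.
\end{Thm}

\begin{Rem}
Condition \eqref{cond} involves the viscosities only through $\lambda/\mu$. It holds for every equilibrium if $\lambda\le0$, in particular under Stokes' hypothesis $2\mu+3\lambda=0$. It holds for all the equilibria of \cite{Liu} if $\lambda\le2\mu/5$.
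\end{Rem}

\begin{Rem}
Along a strong solution, the entropy of each particle differs from its equilibrium value by $c_v\log(J^{\gamma-1}\Theta/\theta_0)$, which is bounded. If $\alpha(\gamma-1)=1$, the solutions in both theorems therefore have entropy bounded uniformly in space and time. If $\alpha(\gamma-1)>1$, the entropy of the polytrope $\rho_0=K\theta_0^\alpha$ increases strictly outward. Such a star satisfies Schwarzschild's criterion, and Theorem \ref{main} still applies to it.
\end{Rem}

\begin{Rem}
Here is a heuristic reading of \eqref{cond}, not used in the proofs. A bulge of the surface warms the gas below it, which then rises and spreads. At a stress-free surface, horizontal stretching at unit rate forces vertical thinning at the rate $\lambda/(2\mu+\lambda)$. Keeping the profile $d^\alpha$ steady would require the rate $1/(\alpha+1)$. Condition \eqref{cond} says that the first rate is the smaller one, so the bulge is reinforced. The sign on which our proof rests changes exactly at $\alpha\lambda=2\mu$ (Lemma \ref{small}). We do not decide stability for $\alpha\lambda\ge2\mu$.
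\end{Rem}

\section{Preliminaries}

From now on the unit of mass is chosen so that $\mu=1$. We put $\nu=2+\lambda\ge4/3$.

\subsection{Korn's inequality, Hardy's inequality and elliptic estimates}

\begin{Lem}
For $v\in H^1$,
\begin{equation}\label{Korn}
\|v\|_{H^1}^2\lesssim\int_\Omega\Sb[v]:\nabla\bar v\,dx+\|\rho_0^{1/2}v\|_{L^2}^2 .
\end{equation}
If $1<q\le\infty$ and $\vartheta\in W^{1,q}$ vanishes on $\Gamma$, then
\begin{equation}\label{Hardy}
\|\vartheta/\theta_0\|_{L^q}+\|\rho_0\vartheta\|_{W^{1,q}}\lesssim\|\vartheta\|_{W^{1,q}} .
\end{equation}
\end{Lem}

\begin{proof}
The integrand in \eqref{Korn} controls the square of the trace-free symmetric part of $\nabla v$. In three dimensions the $L^2$ norms of this part and of $v$ control $\|v\|_{H^1}$ \cite{Dain}. If \eqref{Korn} failed, there would be a sequence normalized in $H^1$ along which its right side tends to zero. A subsequence converges in $L^2$, and the limit is zero since $\rho_0>0$ in $\Omega$. This contradicts \cite{Dain}. The bound \eqref{Hardy} follows from Hardy's inequality $\|\vartheta/d\|_{L^q}\lesssim\|\nabla\vartheta\|_{L^q}$, because $|\nabla\rho_0|\lesssim d^{\alpha-1}$ by \eqref{profile}.
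\end{proof}

We fix $c_*$ so small that \eqref{Korn} holds with the integrand $\Sb^{ij}_\eta[v]a^k_jv^i_{,k}$, for real $v$, whenever $|\nabla\xi|\le c_*$.

We shall use the standard $L^q$ elliptic theory \cite{ADN} in the following form. Consider a second order system in divergence form, with $C^1(\overline\Omega)$ coefficients, whose form is coercive on $H^1$ modulo the $L^2$ norm. Let $v\in H^1$ be a weak solution with right side $\dv F+f$ and either the natural or the zero Dirichlet boundary condition. Then, for $2\le q<\infty$,
\begin{equation}\label{ADN}
\|v\|_{W^{2,q}}\lesssim\|F\|_{W^{1,q}}+\|f\|_{L^q}+\|v\|_{H^1}.
\end{equation}
The constant is uniform over compact families of such coefficients.

\subsection{Differentiation of $J$, $A$, $\Gc$ and the linearized equations}

At the identity, the derivatives of $J$ and $A^k_i$ in the direction $\xi$ are $\dv\xi$ and $-\xi^k_{,i}$. Denote the derivative of $\Gc$ by $\Gc'\xi$. If $|\nabla\eta_j-\mathbb I_3|\le1/2$ and $\xi=\eta_1-\eta_2$, then $|\Gc[\eta_1]-\Gc[\eta_2]|$ and $|\Gc'\xi|$ are both bounded by $C\int_\Omega|x-y|^{-3}|\xi(x)-\xi(y)|\,dy$. Since $\Omega$ is convex, Minkowski's inequality gives
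\begin{equation}\label{grav}
\|\Gc[\eta_1]-\Gc[\eta_2]\|_{L^q}+\|\Gc'\xi\|_{L^q}\lesssim\|\nabla\xi\|_{L^q}.
\end{equation}

For time dependence $e^{zt}$ with $z\neq0$, and a forcing $(F,f)$, the linearization of \eqref{Lag} is
\begin{equation}\label{lin}
\left\{
\begin{aligned}
&v=z\xi,\qquad z\rho_0v^i-\Sigma^{ik}_{,k}+\rho_0(\Gc'\xi)^i=F^{ik}_{,k}+f^i,\\
&zc_v\rho_0\vartheta+p_0\dv v-\kappa\dv(\nabla\vartheta+\mathcal M\xi)+\rho_0\epsilon_0\Big(b_1\dv\xi-b_2\frac{\vartheta}{\theta_0}\Big)=F^{0k}_{,k}+f^0,\\
&\vartheta=0,\qquad(\Sigma^{ik}+F^{ik})x_k=0\qquad\text{on }\Gamma,
\end{aligned}
\right.
\end{equation}
where
\[
\Sigma^{ik}=\Sb^{ik}[v]+p_0\xi^k_{,i}-R\rho_0\vartheta\delta^{ik},\qquad
\mathcal M\xi=(\dv\xi\,\mathbb I_3-\nabla\xi-\nabla\xi^\intercal)\nabla\theta_0 .
\]
Weak solutions and test functions are taken in $H^1\times H^1_0$. We call $z$ an \emph{eigenvalue} if there is a nonzero weak solution with $F=f=0$.

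The Eulerian variations are
\[
\dot\rho=-\dv(\rho_0\xi),\qquad \dot\theta=\vartheta-\xi\cdot\nabla\theta_0,\qquad \dot p=R(\theta_0\dot\rho+\rho_0\dot\theta).
\]

\begin{Lem}\label{Euler}
Let $\xi,\vartheta\in H^1\cap C^1(\overline\Omega\setminus\{0\})$, $v=z\xi$ and $\nabla\dot\psi\in L^2(\R^3)$. Suppose that $\vartheta=0$ and $\Sb[v]\omega=0$ on $\Gamma$, and that, in distributions away from the origin,
\begin{equation}\label{eul}
\left\{
\begin{aligned}
&z\rho_0v+\nabla(\dot p-\nu\dv v)+\curl\curl v+\dot\rho\nabla\psi_0+\rho_0\nabla\dot\psi=0&&\text{in }\Omega,\\
&c_v\rho_0(z\dot\theta+v\cdot\nabla\theta_0)+p_0\dv v=\kappa\Delta\dot\theta+\epsilon_0\big((1+b_1)\dot\rho+b_2\rho_0\dot\theta/\theta_0\big)&&\text{in }\Omega,\\
&\Delta\dot\psi=4\pi G\dot\rho&&\text{in }\R^3.
\end{aligned}
\right.
\end{equation}
Then $(\xi,\vartheta)$ is a weak solution of \eqref{lin} with $F=f=0$.
\end{Lem}

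\begin{proof}
Test functions vanishing near the origin are dense in $H^1$, so the origin can be ignored. The zero extension of $\rho_0$ belongs to $W^{1,1}(\R^3)$. For smooth $\xi$, integration by parts gives
\[
\Gc'\xi=G\int\frac{x-y}{|x-y|^3}\dv_y\big[(\xi(x)-\xi(y))\rho_0(y)\big]dy=(\xi\cdot\nabla)\nabla\psi_0+\nabla\dot\psi .
\]
The resulting formula for $\Gc'\xi$ extends to $\xi\in H^1$ by density. By \eqref{equil},
\begin{align*}
&(R\rho_0\vartheta\delta^{ik}-p_0\xi^k_{,i})_{,k}=\dot p_{,i}+\dot\rho\,\psi_{0,i}-\rho_0\,\xi\cdot\nabla\psi_{0,i},\\
&\kappa\dv(\nabla\vartheta+\mathcal M\xi)=\kappa\Delta\dot\theta-\dv(\rho_0\epsilon_0\xi),\\
&\dv(\rho_0\epsilon_0\xi)+\rho_0\epsilon_0(b_1\dv\xi-b_2\vartheta/\theta_0)=-\epsilon_0\big((1+b_1)\dot\rho+b_2\rho_0\dot\theta/\theta_0\big).
\end{align*}
Since $\dv\Sb[v]=\nu\nabla\dv v-\curl\curl v$, these identities turn \eqref{eul} into the differential equations in \eqref{lin}. Finally, $\Sigma$ is continuous up to $\Gamma$, its divergence is in $L^2$, and $\Sigma\omega=0$ on $\Gamma$. Hence integration by parts produces no boundary term.
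\end{proof}

\subsection{A shooting lemma}

Fix linear coordinates $\y=(\y_+,\y_-)\in\R^n\times\R^{n'}$ and put $Q(\y)=|\y_+|^2-|\y_-|^2$. Consider a real system $\y'=M(s)\y$, with $M$ bounded on $[s_*,\infty)$. We say that it satisfies the \emph{cone condition} if, for some $c>0$ and all solutions,
\begin{equation}\label{cone}
Q(\y)'\ge c|\y|^2\qquad\text{for }s\ge s_* .
\end{equation}
A \emph{frame} is an ordered set $(\y^1,\dots,\y^n)$ of linearly independent solutions. It is \emph{regular} if no nontrivial linear combination of them is bounded on $[s_*,\infty)$.

\begin{Lem}\label{shoot}
Consider systems satisfying the cone condition with the same $Q$ and $s_*$.
\begin{enumerate}
\item A solution is bounded on $[s_*,\infty)$ if and only if $Q(\y)\le0$ there. In that case it decays exponentially.
\item For a regular frame, $\det(\y^1_+,\dots,\y^n_+)(s)\ne0$ for all large $s$. We call its sign the \emph{index} of the frame.
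\item If frames of such systems converge pointwise on $[s_*,\infty)$ to a regular frame, then they are eventually regular and have the same index as the limit. In particular, the index is constant along a continuous path of regular frames.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{cone}, $Q'\ge c'|Q|$ for some $c'>0$. If $Q$ is positive somewhere, it grows exponentially from there on. Otherwise $|Q|$ decays exponentially and $c\int_s^\infty|\y|^2\le|Q(\y(s))|$. As $M$ is bounded, this proves (1).

For a regular frame, the open sets $\{b\in\R^n:|b|=1,\ Q(\sum b_j\y^j(s))>0\}$ increase with $s$ and cover the unit sphere. By compactness one of them, say for $s=L$, is the whole sphere. Then $\sum b_j\y^j_+(s)\ne0$ for $b\ne0$ and $s\ge L$, which proves (2). The positivity of $Q$ on the span at $s=L$, and the sign of the determinant there, persist under small perturbations. By \eqref{cone} the positivity propagates to $s\ge L$. This proves (3).
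\end{proof}

A change of basis in a frame multiplies the index by the sign of its determinant.

\section{Growing modes}

This section is devoted to the following result.

\begin{Prop}\label{modes}
Assume \eqref{cond}. For all large $\ell$ there is $z_\ell$ satisfying \eqref{rate} with the following property. For every real spherical harmonic $Y$ of degree $\ell$, the system \eqref{lin} with $z=z_\ell$ and $F=f=0$ has a real weak solution with $\xi\cdot\omega=Y$ on $\Gamma$.
\end{Prop}

Section 4.1 introduces the system obtained in the limit $\ell\to\infty$. We compute its index for large, zero and small growth rate in Sections 4.2, 4.3 and 4.4. Section 4.5 justifies the limit and completes the proof.

\subsection{The surface problem}

The independent variable is the scaled depth $s>0$, and $Z\ge0$ is the scaled growth rate. The unknown $\y=(P,V,U,W,\tau)$ solves
\begin{equation}\label{surf}
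P'=V+(\alpha+1)s^\alpha N,\quad V'=P,\quad U'=W+V,\quad W'=U+D,\quad \tau'=-\tau/2,
\end{equation}
where
\begin{equation}\label{ND}
N=\frac{P-T-\alpha\nu W/s}{m},\qquad D=-\frac{\alpha s^\alpha W+Z(P-T)}{m},
\end{equation}
\[
m=s^{\alpha+1}+\nu Z,\qquad T=s^\alpha e^{-s/2}\tau=\zeta s^\alpha e^{-s},\qquad \zeta:=\tau(0).
\]
The relations \eqref{ND} are equivalent to
\begin{equation}\label{ND2}
ZN+D+\alpha W/s=0,\qquad P=s^{\alpha+1}N+T-\nu D .
\end{equation}
Here $U$ and $W$ are the horizontal and inward velocities, $V$ is the vorticity, $D$ is the divergence, $N$ is the relative density variation, $P$ is the effective pressure, and $\zeta$ is the elevation of the surface.

For $Z>0$ the coefficients of \eqref{surf} are locally integrable on $[0,\infty)$, and we impose
\begin{equation}\label{surfbc}
P=2U,\qquad V=-2W,\qquad Z\tau=-W\qquad\text{at }s=0.
\end{equation}
Let $\y^1$ and $\y^2$ be the solutions of \eqref{surf}, \eqref{surfbc} with $(U,W)(0)=(1,0)$ and $(0,1)$, respectively.

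Take $\y_+=\frac12(P+V,U+W)$ and $\y_-=\frac12(P-V,U-W,2\tau)$, so that $Q=PV+UW-\tau^2$. With $q=Z/m\in[0,1]$, we have for $s\ge1$
\begin{equation}\label{cone2}
Q'=|\y|^2+VW-qPU+O(s^{-1})|\y|^2\ge\big(\tfrac12-O(s^{-1})\big)|\y|^2,
\end{equation}
uniformly in $Z\ge0$. So the cone condition holds with $s_*$ independent of $Z$.

Write $(y_1,\dots,y_4)=(P,V,U,W)$. When $\tau=0$, the system reads
\begin{equation}\label{four}
y_1'=c_1y_1+y_2-c_2y_4,\quad y_2'=y_1,\quad y_3'=y_2+y_4,\quad y_4'=y_3-c_3y_4-qy_1,
\end{equation}
with $c_1=(\alpha+1)s^\alpha/m$, $c_2=\alpha\nu c_1/s$ and $c_3=\alpha s^\alpha/m\le\alpha/s$. The minors $w_{ij}=y_i\tilde y_j-y_j\tilde y_i$ of two solutions satisfy
\begin{equation}\label{minors}
\begin{aligned}
w_{12}'&=c_1w_{12}+c_2w_{24},& w_{13}'&=c_1w_{13}+w_{12}+w_{14}+w_{23}+c_2w_{34},\\
w_{23}'&=w_{13}+w_{24},& w_{14}'&=(c_1-c_3)w_{14}+w_{13}+w_{24},\\
w_{34}'&=-c_3w_{34}+w_{24}+qw_{13},& w_{24}'&=-c_3w_{24}+w_{14}+w_{23}+qw_{12}.
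\end{aligned}
\end{equation}
All off-diagonal coefficients are nonnegative. Hence nonnegativity and positivity of the six minors are preserved as $s$ increases.

\begin{Lem}\label{unb}
For every $Z>0$ the solution $\y^1$ is unbounded.
\end{Lem}

\begin{proof}
It solves \eqref{four} with data $(2,0,1,0)$. Let $\tilde y$ solve \eqref{four} with data $(0,0,0,1)$. The minors are nonnegative at $s=0$, and so for all $s$. The sum $w=w_{13}+w_{14}+w_{23}+w_{24}$ satisfies $w(0)=2$ and $w'\ge(2-c_3)w$. Thus $w\gtrsim s^{-\alpha}e^{2s}$ for $s\ge1$. On the other hand, \eqref{four} gives $\frac12(|\tilde y|^2)'\le(\frac32+O(s^{-1}))|\tilde y|^2$, so $|\tilde y|\lesssim s^Ce^{3s/2}$. Since $w\lesssim|\y^1||\tilde y|$, the lemma follows.
\end{proof}

\subsection{Large growth rates}

\begin{Lem}\label{large}
For large $Z$ the frame $(\y^1,\y^2)$ is regular with index $+1$.
\end{Lem}

\begin{proof}
As $Z\to\infty$ the coefficients converge in $L^1_{\rm loc}[0,\infty)$, and $\tau(0)\to0$. The limit system inherits the cone condition. The limit frame has $\tau=0$ and solves
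\[
P'=V,\qquad V'=P,\qquad U'=W+V,\qquad W'=U-P/\nu .
\]
The limit of $\y^1$ has $P+V=2e^s$. The limit of $\y^1+\y^2$ has $P=-V=2e^{-s}$ and
\[
U+W=(1-1/\nu)e^s+(1+1/\nu)e^{-s}.
\]
Since $\nu>1$, the limit frame is regular with index $+1$. Now apply Lemma \ref{shoot}(3).
\end{proof}

\subsection{Zero growth rate}

In this subsection $Z=0$, and $\nu$ may be any nonnegative number. Put $c=\alpha(\alpha+1)\nu$. The system is
\begin{equation}\label{zero}
P'=V+\frac{\alpha+1}{s}(P-T)-\frac{c}{s^2}W,\quad V'=P,\quad U'=W+V,\quad W'=U-\frac{\alpha}{s}W .
\end{equation}
The estimate \eqref{cone2} is uniform for bounded $\nu$.

Call a solution \emph{flat} if $P=O(s^\alpha)$ and $V,U,W\to0$ as $s\to0$. Then
\[
V=\int_0^sP\,dt,\qquad U=\int_0^s(W+V)\,dt,\qquad W=s^{-\alpha}\int_0^st^\alpha U\,dt .
\]
These Volterra equations determine $V,U,W$ from $P$. For $s\le1$ they give
\begin{equation}\label{flat}
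\frac{|V|}{s^{\alpha+1}}+\frac{|U|}{s^{\alpha+2}}+\frac{|W|}{s^{\alpha+3}}\lesssim\sup_{t\le s}\frac{|P(t)|}{t^\alpha}.
\end{equation}
Write $P=(\alpha+1)T+s^{\alpha+1}\big((\alpha+1)\zeta\log s+\varphi\big)$. The first equation of \eqref{zero} becomes
\[
\varphi'=(\alpha+1)\zeta\,\frac{e^{-s}-1}{s}+\frac{V}{s^{\alpha+1}}-\frac{cW}{s^{\alpha+3}} .
\]
The right side is bounded near $0$ by \eqref{flat}, so $\varphi(0)$ exists. Conversely, given $(\varphi(0),\zeta)$, the integrated equation is a contraction for $\varphi\in C[0,s_0]$ if $s_0$ is small. Thus the flat solutions are parametrized by $(\varphi(0),\zeta)\in\R^2$, continuously in $\nu$. Let $\f^1$ and $\f^2$ correspond to $(1,0)$ and $(0,1)$.

\begin{Lem}\label{zerolem}
For every $\nu\ge0$ the frame $(\f^1,\f^2)$ is regular with index $+1$.
\end{Lem}

\begin{proof}
\textbf{Step 1: A Hankel transform.}
Suppose that a flat solution is bounded. By Lemma \ref{shoot} it decays exponentially, and we may assume $\zeta\ge0$. Eliminating $P$ and $U$ gives
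\begin{equation}\label{VW}
-V''+\frac{\alpha+1}{s}V'+V-\frac{c}{s^2}W=(\alpha+1)\zeta s^{\alpha-1}e^{-s},\qquad V=\Big(W'+\frac{\alpha}{s}W\Big)'-W .
\end{equation}
Let $j(t)$ be the multiple of the Bessel function $t^{-1-\alpha/2}J_{1+\alpha/2}(t)$ with $j(0)=1$. We use the following classical facts \cite{Watson}. The function $j$ is even and entire, its even Taylor coefficients are nonzero, and its derivatives are bounded on $\R$. For $t>0$,
\[
j''+\frac{\alpha+3}{t}j'+j=0,\qquad |j(t)|\lesssim(1+t)^{-(\alpha+3)/2}.
\]
In particular $j\in L^1(0,\infty)$. Finally, Weber's integral $\int_0^\infty e^{-ts^2}j(ks)s^{\alpha+3}ds$ is a positive multiple of $t^{-2-\alpha/2}e^{-k^2/(4t)}$.

The function $u\mapsto u^{-3/2}e^{-\sqrt u}$ is completely monotone and vanishes at infinity. By Bernstein's theorem \cite{Widder}, $s^{-3}e^{-s}$ is therefore an integral of the Gaussians $e^{-ts^2}$, $t>0$, against a positive measure. Weber's integral and Fubini's theorem give
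\begin{equation}\label{pos}
\Upsilon(k):=\int_0^\infty s^\alpha e^{-s}j(ks)\,ds>0\qquad(k\ge0).
\end{equation}

Define the smooth even function
\[
H(k)=-\int_0^\infty\frac{W(s)}{s}\,j(ks)\,ds .
\]
The function $W/s$ is bounded and tends to zero at $s=0$. Substituting $t=ks$ and using dominated convergence, we get
\begin{equation}\label{kH}
kH(k)\to0\qquad\text{as }k\to\infty .
\end{equation}
The function $\Phi(s)=sj(ks)$ satisfies
\begin{align*}
-\Phi''-(\alpha+1)(\Phi/s)'+\Phi&=(1+k^2)\Phi,\\
\Phi''-\frac{\alpha}{s}\Phi'-\Phi&=-(1+k^2)sj(ks)-(2\alpha+1)kj'(ks)-\frac{\alpha}{s}j(ks).
\end{align*}
Moreover,
\[
H'=-\int_0^\infty Wj'(ks)\,ds,\qquad H''+\frac{\alpha+3}{k}H'=\int_0^\infty Wsj(ks)\,ds .
\]
Multiply both equations of \eqref{VW} by $\Phi$ and integrate by parts. The boundary terms vanish by \eqref{flat}. Eliminating $\int V\Phi$, we obtain
\begin{equation}\label{DH}
\begin{aligned}
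\mathcal DH&:=-(1+k^2)\Big(H''+\frac{\alpha+3}{k}H'\Big)+(2\alpha+1)kH'+\Big(\alpha+\frac{c}{1+k^2}\Big)H\\
&\phantom{:}=\frac{(\alpha+1)\zeta\,\Upsilon(k)}{1+k^2}.
\end{aligned}
\end{equation}

\textbf{Step 2: The frame is regular.}
The zeroth order coefficient of $\mathcal D$ is positive. So $\mathcal DH\le0$ at any nonpositive minimum of $H$. This includes $k=0$, where $H'/k$ equals $H''$.

Suppose that $\zeta>0$. Then $\mathcal DH>0$ by \eqref{pos}, and $H\to0$ at infinity. Hence $H>0$ everywhere. We have $\mathcal Dk^\beta=-(\beta-\alpha)(\beta+1)k^\beta+O(k^{\beta-2})$, so there is $k_0$ with
\[
\mathcal D(k^{-1}+k^{-2})=-(\alpha+2)k^{-2}+O(k^{-3})<0\qquad(k\ge k_0).
\]
The maximum principle on $[k_0,\infty)$ gives $H\ge\varepsilon(k^{-1}+k^{-2})$ for some $\varepsilon>0$. This contradicts \eqref{kH}.

Thus $\zeta=0$, and the maximum principle applied to $\pm H$ gives $H\equiv0$. Differentiating at $k=0$, we find that all even moments of $W/s$ vanish. Its cosine transform is analytic in a strip, so it vanishes too. Therefore $W=0$, and then $U=V=P=0$.

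\textbf{Step 3: The index.}
By Step 2 and Lemma \ref{shoot}(3), the index does not depend on $\nu$. Take $\nu=0$, so that $c_2=q=0$ in \eqref{four}. The first four components $f^1_i$ of $\f^1$ are positive near $s=0$, and by \eqref{four} they stay positive. The Volterra equations show that, as $s\to0$,
\[
s\Big(\frac{f^2_i}{f^1_i}\Big)_{i=1}^4\longrightarrow\Big(\alpha+1,\ \alpha+2,\ \alpha+3,\ (\alpha+3)\frac{2\alpha+4}{2\alpha+3}\Big).
\]
These four numbers increase strictly. Hence $w_{ij}=f^1_if^2_j-f^1_jf^2_i>0$ for $i<j$ and small $s$. These minors solve \eqref{minors}, with the additional positive terms $c_1Tf^1_j$ in the equations for $w_{1j}$. So they stay positive, and
\[
4\det(\f^1_+,\f^2_+)=w_{13}+w_{14}+w_{23}+w_{24}>0.\qedhere
\]
\end{proof}

\subsection{Small growth rates}

We return to $\nu=2+\lambda$ and put $\varkappa=(2-\alpha\lambda)/\nu$.

\begin{Lem}\label{small}
If $\varkappa\ne0$, then for small $Z>0$ the frame $(\y^1,\y^2)$ is regular with index $-\operatorname{sign}\varkappa$.
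\end{Lem}

\begin{proof}
Let $0<Z\le1$ and $0<s\le1$. Constants in this proof are independent of $Z$. We parametrize the solutions of \eqref{surf}, \eqref{surfbc} by $(u,\zeta)$, where $U(0)=Zu$ and $W(0)=-Z\zeta$.

\textbf{Step 1: A new unknown.}
Set
\[
\sigma=N-\alpha\zeta e^{-s}/s,\qquad \widetilde W=W+Z\zeta e^{-s},
\]
so that $\widetilde W(0)=0$. By \eqref{ND2} and \eqref{surf},
\begin{gather}
Z\sigma+D+\alpha\widetilde W/s=0,\label{sA}\\
P+\nu D=s^{\alpha+1}\sigma+(\alpha+1)T,\qquad P'=V+(\alpha+1)(s^\alpha\sigma+\alpha T/s).\label{sB}
\end{gather}
By \eqref{ND}, $D$ is absolutely continuous on $[0,1]$, with $D(0)=-2Zu/\nu$. Thus $\widetilde W'(0)=Z(\lambda u/\nu-\zeta)$. It follows from \eqref{sA} that $\sigma$ is continuous at $0$, with
\begin{equation}\label{s0}
\sigma(0)=\varkappa u+\alpha\zeta .
\end{equation}
Differentiating the first identity of \eqref{sB} and using the second gives
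\begin{equation}\label{sC}
\nu D'=s^{\alpha+1}\sigma'-V-(\alpha+1)T .
\end{equation}
Let $\mathcal Hf=s^{-2}\int_0^stf(t)\,dt$. Then $(\widetilde W/s)'=\mathcal H\widetilde W''$ and $\widetilde W''=\widetilde W+V+D'$. Differentiate \eqref{sA}, multiply by $\nu$ and insert \eqref{sC}. The result is
\begin{equation}\label{sD}
m\sigma'+\alpha\mathcal H(s^{\alpha+1}\sigma')=\mathcal R:=(1+\alpha\mathcal H)\big(V+(\alpha+1)T\big)-\alpha\nu\mathcal H(\widetilde W+V).
\end{equation}

\textbf{Step 2: Uniform estimates.}
The function $I=\int_0^st^{\alpha+2}\sigma'dt$ satisfies $I'+\alpha s^\alpha I/m=s^{\alpha+2}\mathcal R/m$ and $I(0)=0$. Hence $|I|\le\int_0^st^{\alpha+2}|\mathcal R|m^{-1}dt$. Since $|\sigma'|\le|\mathcal R|/m+\alpha s^{-\alpha-3}|I|$, we obtain
\begin{equation}\label{sE}
s|\sigma'(s)|\le2\sup_{t\le s}\frac{t|\mathcal R(t)|}{m(t)} .
\end{equation}
Let $B(s)=\sup_{t\le s}t|\sigma(t)|$. By \eqref{sB}, $(P,V,U,W)$ solves a system with constant coefficients and a forcing of size $O\big(s^{\alpha-1}(|\zeta|+B(s))\big)$. Therefore
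\begin{equation}\label{sF}
|P|+|V|+|U|+|W|+|D|\lesssim Z(|u|+|\zeta|)+s^\alpha(|\zeta|+B(s)).
\end{equation}
Integrating $V'=P$ and $W'=U+D$ once more gives
\[
|V|+|W|\lesssim Z|\zeta|+sZ|u|+s^{\alpha+1}(|\zeta|+B(s)).
\]
Thus $|\mathcal R|\lesssim(Z+s^\alpha)|\zeta|+sZ|u|+s^{\alpha+1}B(s)$. By Young's inequality, $sZ/m\lesssim\min\{s,Z^{1/(\alpha+1)}\}$. Also $s^{\alpha+1}/m$ is increasing in $s$. So \eqref{sE} yields
\begin{equation}\label{sG}
|\sigma'(s)|\lesssim|\zeta|\Big(1+\frac{s^\alpha}{m}\Big)+|u|\min\{s,Z^{1/(\alpha+1)}\}+B(s).
\end{equation}
Now use \eqref{s0}, the bound $B(s)\le s\sup_{t\le s}|\sigma(t)|$ and Gronwall's inequality. We find
\begin{equation}\label{sH}
\begin{aligned}
|\sigma-\varkappa|&\lesssim s^2&&\text{if }(u,\zeta)=(1,0),\\
|\sigma|&\lesssim\log(2/Z)&&\text{if }(u,\zeta)=(0,1).
\end{aligned}
\end{equation}

\textbf{Step 3: Passage to the limit.}
Fix a small $s_0>0$. By \eqref{sH} there is $u_Z=O(\log(2/Z))$ such that the solution with parameters $(u_Z,1)$ has $\sigma(s_0)=0$. For this solution \eqref{sG} gives $|\sigma'|\le C(s^{-1}+B(s_0))$ on $(0,s_0]$, with $C$ independent of $Z$ and of small $s_0$. Integrating from $s_0$, we get $B(s_0)\le C+Cs_0^2B(s_0)$. Thus $B(s_0)\lesssim1$ if $s_0$ is small enough.

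By \eqref{sF}, the two solutions with parameters $(1,0)$ and $(u_Z,1)$ satisfy
\[
|P|+|V|+|U|+|W|\lesssim Z\log(2/Z)+s^\alpha\qquad(0<s\le s_0).
\]
Every sequence $Z\to0$ therefore has a subsequence along which they converge, locally uniformly on $(0,\infty)$, to flat solutions of \eqref{zero}. For the first one, \eqref{sB} and \eqref{flat} show that $\sigma$ converges to $s^{-\alpha-1}(P-\alpha\nu W/s)=\varphi+O(s)$. So $\varphi(0)=\varkappa$ by \eqref{sH}.

The limit frame is thus $(\varkappa\f^1,\f^2+b\f^1)$ for some $b\in\R$. By Lemma \ref{zerolem} it is regular with index $\operatorname{sign}\varkappa$. The frame before the limit is $(Z\y^1,Zu_Z\y^1-Z\y^2)$, which comes from $(\y^1,\y^2)$ by a change of basis of determinant $-Z^2$. Lemma \ref{shoot}(3) completes the proof.
\end{proof}

\subsection{Separation of variables in the ball}

Let $Y$ have degree $\ell\ge2$, and put
\[
h=(\ell(\ell+1))^{-1/2},\qquad r=e^{-hs},\qquad z=p_*h^{\alpha+1}Z .
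\]
Primes denote derivatives in $s\in[0,\infty)$, so $\partial_r=-(hr)^{-1}\partial_s$. We look for a solution of \eqref{eul} of the form
\begin{gather*}
v=-WY\omega+hU\nabla_\Gamma Y,\qquad \dot\rho=\frac{\rho_0N}{p_*h^{\alpha+2}r}\,Y,\qquad \dot\psi=h^{-1/2}\Psi Y,\\
\dot\theta=\Big(\frac{\theta_*\zeta}{p_*h^{\alpha+1}}\,r^\ell+h^{-1/2}X\Big)Y .
\end{gather*}
Note that $r^\ell Y$ is harmonic. Outside $\Omega$ we take $\dot\psi=h^{-1/2}\Psi(0)r^{-\ell-1}Y$. Put $\tau=\zeta e^{-s/2}$, and define $D,V,P,T$ by
\[
\dv v=\frac{D\,Y}{hr},\quad \curl v=-\frac Vr\,\omega\times\nabla_\Gamma Y,\quad \dot p-\nu\dv v=\frac{PY}{hr},\quad R\rho_0\dot\theta=\frac{TY}{hr}.
\]
Then
\[
\curl\curl v=\frac{V}{h^2r^2}Y\omega-\frac{V'}{hr^2}\nabla_\Gamma Y,\qquad \Delta(XY)=\frac{X''-hX'-X}{h^2r^2}\,Y .
\]
Introduce the coefficients
\[
\varpi=\frac{p_0}{p_*h^{\alpha+1}},\qquad \Lambda=\frac{\rho_0'}{\rho_0},\qquad g=\frac{hr}{R\theta_0},\qquad e_h=\frac{R\theta_*\rho_0}{p_*h^\alpha}\,r^{\ell+1}e^{s/2}.
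\]
We have $T=e_h\tau+h^{1/2}rR\rho_0X$. The definitions of $\dot\rho$ and $\dot p$ say that $ZN+D+\Lambda W=0$ and $P=\varpi N+T-\nu D$. Equivalently,
\begin{equation}\label{NDh}
N=\frac{P-T-\nu\Lambda W}{\varpi+\nu Z},\qquad D=-\frac{\varpi\Lambda W+Z(P-T)}{\varpi+\nu Z}.
\end{equation}
The equations \eqref{eul}, together with the definitions of $V$, $D$ and $\tau$, become
\begin{equation}\label{ball}
\left\{
\begin{aligned}
&P'=V+\varpi'N-hP-h^{1/2}r\rho_0\Psi'-h^2r^2z\rho_0W,\\
&V'=P+h^{1/2}r\rho_0\Psi+h^2r^2z\rho_0U,\\
&U'=W+V+hU,\qquad W'=U+D+2hW,\qquad \tau'=-\tau/2,\\
&\kappa(X''-hX'-X)=h^{3/2}r\big(c_vzT/R+c_v\rho_0\theta_0'W+p_0D\big)\\
&\hspace{4.2cm}-h^{1/2}\epsilon_0g\big((1+b_1)\varpi N+b_2T\big),\\
&\Psi''-h\Psi'-\Psi=4\pi Gh^{1/2}g\varpi N .
\end{aligned}
\right.
\end{equation}
This is a linear system for $\y=(P,V,U,W,\tau,X,X',\Psi,\Psi')$. At $s=0$ we impose
\begin{equation}\label{ballbc}
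\begin{gathered}
P=2U+4hW,\qquad V=-2W-2hU,\\
Z\tau=-W,\qquad X=0,\qquad \Psi'=h(\ell+1)\Psi .
\end{gathered}
\end{equation}
The first two conditions are the normal and tangential parts of $\Sb[v]\omega=0$. The next two give $\vartheta=0$ on $\Gamma$. The last makes $\dot\psi$ of class $C^1$ across $\Gamma$.

\begin{proof}[\textbf{Proof of Proposition \ref{modes}}]
By \eqref{cond}, $\varkappa>0$. Lemmas \ref{large} and \ref{small} give $0<Z_1<Z_2$ at which $(\y^1,\y^2)$ is regular, with indices $-1$ and $+1$. We restrict $Z$ to $[Z_1,Z_2]$.

We have $d\le hs$, $hr/d\le1/s$ and $r^{\ell+1}\le e^{-s}$. Together with \eqref{profile}, these give
\begin{equation}\label{coef}
\varpi\lesssim s^{\alpha+1},\quad \frac{|\varpi'|}{\varpi}+|\Lambda|+g\lesssim\frac1s,\quad e_h\lesssim s^\alpha e^{-s/2},\quad \rho_0\lesssim\min\{1,s^\alpha\},
\end{equation}
uniformly in $h$ and $s>0$. For fixed $s$, as $h\to0$,
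\[
\varpi\to s^{\alpha+1},\qquad \varpi'\to(\alpha+1)s^\alpha,\qquad \Lambda\to\alpha/s,\qquad e_h\to s^\alpha e^{-s/2}.
\]
By \eqref{NDh} and \eqref{coef}, every term of \eqref{ball} carrying an explicit positive power of $h$ is bounded by $Ch^{1/2}(1+s^{\alpha-1}\mathbf 1_{\{s<1\}})|\y|$. This includes the terms coming from $X$ through $T$. We draw two conclusions.

First, by dominated convergence, the coefficients of \eqref{ball} converge in $L^1_{\rm loc}[0,\infty)$, uniformly in $Z\in[Z_1,Z_2]$. The limit is the direct sum of \eqref{surf}, $X''=X$ and $\Psi''=\Psi$. The boundary conditions converge to \eqref{surfbc}, $X=0$ and $\Psi'=\Psi$.

Second, take
\[
\y_+=\tfrac12(P+V,\ U+W,\ X+X',\ \Psi+\Psi'),\qquad Q=PV+UW-\tau^2+XX'+\Psi\Psi'.
\]
The computation \eqref{cone2}, with $q=Z/(\varpi+\nu Z)$, gives $Q'\ge(\frac12-O(s^{-1}+h^{1/2}))|\y|^2$ for $s\ge1$. So the cone condition holds with one $s_*$ for all small $h$ and for the limit system.

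Consider the frame of solutions of \eqref{ball}, \eqref{ballbc} for which $(U,W,X',\Psi)(0)$ runs through the standard basis of $\R^4$. As $h\to0$ it converges pointwise to the frame consisting of $\y^1$, $\y^2$, the solution $X=\sinh s$ and the solution $\Psi=e^s$. At $Z_1$ and $Z_2$ this limit frame is regular and has the index of $(\y^1,\y^2)$. By Lemma \ref{shoot}(3), for all large $\ell$ the frame has index $-1$ at $Z_1$ and $+1$ at $Z_2$. It depends continuously on $Z$, so it fails to be regular at some $Z^{(\ell)}\in(Z_1,Z_2)$. Thus \eqref{ball}, \eqref{ballbc} has a nonzero bounded solution at $Z^{(\ell)}$. The number $z_\ell=p_*h^{\alpha+1}Z^{(\ell)}$ satisfies \eqref{rate}.

We claim that $W(0)\ne0$ for large $\ell$. Otherwise, normalize $|\y(0)|=1$ and pass to the limit along a subsequence. We obtain a nonzero solution of the limit problem with $W(0)=0$ and $Q\le0$ on $[s_*,\infty)$. It is bounded by Lemma \ref{shoot}(1). But it is a combination of $\y^1$, $X=\sinh s$ and $\Psi=e^s$. These involve disjoint components, and all three are unbounded, the first by Lemma \ref{unb}. This contradiction proves the claim.

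Normalize $W(0)=-z_\ell$, and put $\xi=v/z_\ell$ and $\vartheta=\dot\theta+\xi\cdot\nabla\theta_0$. Then $\xi\cdot\omega=Y$ on $\Gamma$. The functions $\xi,\vartheta,\dot\psi$ are bounded and $C^1$ on $\overline\Omega\setminus\{0\}$, with gradients $O(1/r)$. So they belong to $H^1$, and Lemma \ref{Euler} applies.
\end{proof}

\section{Existence and instability proofs}

We now show that real eigenvalues give rise to exact solutions of \eqref{Lag}. Condition \eqref{cond} is not needed for this, and the eigenvalue need not be the dominant one.

\subsection{Solutions to the linearized equations \eqref{lin}}

By \eqref{Korn} we can fix $z_*$ so large that the form
\[
\int_\Omega\big(\Sb[v]:\nabla\bar v+z^{-1}p_0|\dv v|^2+|v|^2\big)dx
\]
has uniformly coercive real part on $H^1$ for all $z$ in
\[
\mathcal O=\{z\in\mathbb C\setminus\{0\}:\operatorname{Re}(1/z)>-1/z_*\}.
\]
This set is the exterior of the closed disc with diameter $[-z_*,0]$.

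\begin{Lem}\label{resolvent}
Every closed vertical strip of finite width contained in $\mathcal O$ contains only finitely many eigenvalues. For eigenvalues in $\mathcal O$, the eigenfunctions belong to $W^{2,6}$. Suppose that the line $\operatorname{Re}z=\beta$ lies in $\mathcal O$ and contains no eigenvalue. Then on this line \eqref{lin} is uniquely solvable, and, uniformly in $z$,
\begin{equation}\label{res}
\|(v,\vartheta)\|_{W^{2,6}}+|z|\,\|(v,\vartheta)\|_{H^1}\lesssim\|F\|_{W^{1,6}}+\|f\|_{L^6}+|z|\,\|(F,f)\|_{L^2}.
\end{equation}
\end{Lem}

\begin{proof}
Substitute $\xi=v/z$ and use
\[
(p_0\xi^k_{,i})_{,k}=(p_0\dv\xi)_{,i}+p_{0,k}\xi^k_{,i}-p_{0,i}\dv\xi .
\]
Since $p_0$ and $\rho_0\vartheta$ vanish on $\Gamma$, the pressure terms contribute nothing on the boundary. The principal part of \eqref{lin} is then
\[
\Big(-\dv\big(\Sb[v]+z^{-1}p_0\dv v\,\mathbb I_3\big)+v,\ \ -\kappa\dv\big(\nabla\vartheta+z^{-1}\mathcal Mv\big)\Big).
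\]
It is triangular with coercive diagonal entries, so it is an isomorphism from $H^1\times H^1_0$ onto the dual space. By \eqref{Hardy} and \eqref{grav}, the remaining terms are bounded from $W^{1,q}\times W^{1,q}_0$ to $L^q$ for $q=2,6$. In particular they are compact as maps into the dual of $H^1\times H^1_0$. Thus \eqref{lin} defines an analytic family of Fredholm operators of index zero on $\mathcal O$.

Testing with $(\bar v,\bar\vartheta)$ gives
\begin{multline*}
\Big|z\int_\Omega\rho_0(|v|^2+c_v|\vartheta|^2)+\int_\Omega\big(\Sb[v]:\nabla\bar v+\kappa|\nabla\vartheta|^2\big)\Big|\\
\lesssim\Big(\|\rho_0^{1/2}\vartheta\|_{L^2}+|z|^{-1}\|v\|_{H^1}+\|(F,f)\|_{L^2}\Big)\|(v,\vartheta)\|_{H^1}.
\end{multline*}
Let $|\arg z|\le3\pi/4$ and $|z|\ge1$. By \eqref{Korn}, the left side controls $|z|\|\rho_0^{1/2}(v,\vartheta)\|_{L^2}^2+\|(v,\vartheta)\|_{H^1}^2$. For large $|z|$ in this sector we obtain
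\begin{equation}\label{H1}
\|(v,\vartheta)\|_{H^1}\lesssim\|(F,f)\|_{L^2}.
\end{equation}
So there are no eigenvalues there. As $\mathcal O$ is connected, the analytic Fredholm theorem shows that the eigenvalues do not accumulate in $\mathcal O$. This proves the first assertion. By continuity, \eqref{H1} holds uniformly on any vertical line in $\mathcal O$ free of eigenvalues.

Now apply \eqref{ADN} first to $v$ and then to $\vartheta$. For $z\in\mathcal O$ bounded away from zero,
\[
\|(v,\vartheta)\|_{W^{2,q}}\lesssim\|F\|_{W^{1,q}}+\|f\|_{L^q}+|z|\,\|(v,\vartheta)\|_{L^q}+\|(v,\vartheta)\|_{W^{1,q}}.
\]
Use this with $q=2$ and then with $q=6$, recalling that $H^1\subset L^6$. This gives the regularity of the eigenfunctions and, with \eqref{H1}, the estimate \eqref{res}.
\end{proof}

\subsection{Contraction mapping}

\begin{Prop}\label{nonlin}
Let $z_0\in\R\setminus[-z_*,0]$ be an eigenvalue, with real eigenfunction $(\xi_0,\vartheta_0)$. Then \eqref{Lag} has a strong solution on a half-line $\{t:z_0t\le-C\}$ such that
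\[
E\big(\xi-e^{z_0t}\xi_0,\ \vartheta-e^{z_0t}\vartheta_0\big)(t)\lesssim e^{3z_0t/2}.
\]
\end{Prop}

\begin{proof}
\textbf{Step 1: Function spaces.}
For Banach spaces $X_1\subset X_0$, let $\mathcal W(X_1,X_0)$ be the Banach space of functions $f(t)=\int_\R e^{i\varsigma t}\hat f(\varsigma)\,d\varsigma$ with finite norm
\[
\int_\R\big(\|\hat f(\varsigma)\|_{X_1}+(1+|\varsigma|)\|\hat f(\varsigma)\|_{X_0}\big)d\varsigma .
\]
For such $f$, the maps $f:\R\to X_1$ and $f_t:\R\to X_0$ are bounded and continuous. Multiplication by a Schwartz function of $t$ is a bounded operator. Put
\[
\mathcal A=\mathcal W(W^{1,6},L^2),\qquad \mathcal B=\mathcal W(L^\infty,L^2),\qquad \mathcal X=\mathcal W(W^{2,6},H^1).
\]
Products correspond to convolutions in $\varsigma$. The spaces $W^{1,6}\subset L^\infty$ are algebras, and $\|f_1f_2\|_{L^2}\le\|f_1\|_{L^2}\|f_2\|_{L^\infty}$. Placing the factor with the larger frequency in $L^2$, we see that $\mathcal A\subset\mathcal B$ are algebras with bounded multiplication.

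Let $\mathcal Z$ consist of the real triples $\w=(\xi,v,\vartheta)$ with $\xi,\xi_t,v,\vartheta\in\mathcal X$ and $\vartheta|_\Gamma=0$, with the sum of the four norms. We do not impose $v=\xi_t$ in $\mathcal Z$. By \eqref{Hardy},
\begin{equation}\label{alg}
\|(\nabla\xi,\nabla v,\nabla\vartheta,\rho_0\vartheta)\|_{\mathcal A}+\|\vartheta/\theta_0\|_{\mathcal B}+\|\nabla\xi\|_{\mathcal W(L^\infty,L^\infty)}\lesssim\|\w\|_{\mathcal Z}.
\end{equation}

\textbf{Step 2: The nonlinear terms.}
The system \eqref{Lag} is \eqref{lin} with $z$ replaced by $\partial_t$ and with $(F,f)=\mathcal N(\w)$. Here $F$ collects the terms of degree at least two in the stress $a^k_j\Sb^{ij}_\eta[v]-R\rho_0\Theta A^k_i$ and in the flux $\kappa a^k_iA^l_i\Theta_{,l}$. All other terms of degree at least two form $f$. We claim that
\begin{equation}\label{series}
\mathcal N(\w)=\sum_{n\ge2}\mathcal N_n(\w,\dots,\w),\qquad \|\mathcal N_n\|_{\mathcal Z^n\to\mathcal A\times\mathcal B}\le C^n,
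\end{equation}
where $\mathcal N_n$ is $n$-linear and acts at each time separately.

The stress and the flux are analytic in $\nabla\xi$ and affine in $\nabla v$, $\nabla\vartheta$, $\rho_0\vartheta$. Their coefficients involve only $p_0,\nabla\theta_0\in C^1(\overline\Omega)$. So \eqref{alg} gives the bound for $F$. Apart from gravity, $f$ is analytic in $\nabla\xi$, $\nabla v$ and $\vartheta/\theta_0$, with bounded coefficients. For the heat source this follows from
\[
\epsilon(\rho_0/J,\Theta)=\epsilon_0J^{-b_1}(1+\vartheta/\theta_0)^{b_2}.
\]
Again \eqref{alg} applies. Finally, the kernel of $\Gc$ is
\[
\frac{1}{|x-y|^2}\,\frac{e+b}{|e+b|^3},\qquad e=\frac{x-y}{|x-y|},\qquad b=\frac{\xi(x)-\xi(y)}{|x-y|}.
\]
It is analytic in $b$ near zero, uniformly in $e$, and $|b|\le\|\nabla\xi\|_{L^\infty}$. The $n$-linear term of $\Gc$ is therefore bounded in $L^\infty$ by $C^n\prod_i\|\nabla\xi_i\|_{L^\infty}$. The last norm in \eqref{alg} gives its bound in $\mathcal B$. This proves \eqref{series}.

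\textbf{Step 3: The fixed point.}
By Lemma \ref{resolvent}, choose $\beta$ with $3/2<\beta/z_0<2$ such that the line $\operatorname{Re}z=\beta$ contains no eigenvalue. For real $(F,f)\in\mathcal A\times\mathcal B$, solve \eqref{lin} at $z=\beta+i\varsigma$ with data $(\hat F,\hat f)(\varsigma)$, and take the inverse Fourier transform of $(\xi,v,\vartheta)$. The result is real, since \eqref{lin} has real coefficients. By \eqref{res} and $\xi=v/z$, this defines a bounded operator $\mathcal S:\mathcal A\times\mathcal B\to\mathcal Z$. The function $e^{\beta t}\mathcal S(F,f)$ solves the time-dependent linear system with forcing $e^{\beta t}(F,f)$, including the equation $v=\xi_t$.

Let $\chi(t)$ be smooth, with $\chi=1$ for $z_0t\le0$ and $\chi=0$ for $z_0t\ge1$. For $\varepsilon>0$ and $\rr\in\mathcal Z$ put
\[
\w=\varepsilon e^{z_0t}(\xi_0,z_0\xi_0,\vartheta_0)+e^{\beta t}\rr,\qquad \Xi(\rr)=\mathcal S\big[e^{-\beta t}\mathcal N(\chi\w)\big].
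\]
The function $\chi e^{bz_0t}$ is a Schwartz function for every $b>0$. Since $0<\beta/z_0<2$, both $\chi\w$ and $\widetilde\w=\chi e^{-\beta t/2}\w$ belong to $\mathcal Z$, with norms $O(\varepsilon+\|\rr\|_{\mathcal Z})$. Moreover,
\[
e^{-\beta t}\mathcal N_n(\chi\w,\dots,\chi\w)=\mathcal N_n(\widetilde\w,\widetilde\w,\chi\w,\dots,\chi\w).
\]
By \eqref{series}, on the ball $\|\rr\|_{\mathcal Z}\le\varepsilon$ the map $\Xi$ is bounded by $C\varepsilon^2$ and has Lipschitz constant at most $C\varepsilon$. For small $\varepsilon$ it has a fixed point. On the half-line $z_0t\le0$ we have $\chi=1$, so $\w$ solves \eqref{Lag} there. Also $|\nabla\xi|+|\vartheta/\theta_0|\le C\varepsilon\le c_*$. On this half-line $e^{\beta t}\le e^{3z_0t/2}$, and a translation of time removes the factor $\varepsilon$.
\end{proof}

The next lemma uses the difference estimate of \cite[Section 5.2]{LY}.

\begin{Lem}\label{unique}
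Two strong solutions on $[0,t_1]$ with the same $(\xi,v,\vartheta)$ at $t=0$ coincide.
\end{Lem}

\begin{proof}
Let $(\xi,v,\vartheta)$ now denote the difference, and put $\mathcal E=\|\rho_0^{1/2}(v,\vartheta)\|_{L^2}^2+\|\xi\|_{H^1}^2$. The velocities and temperatures of both solutions are uniformly Lipschitz in $x$. Test the differences of the equations with $v$ and $\vartheta$. By the choice of $c_*$, \eqref{Hardy}, \eqref{grav} and Young's inequality,
\[
\frac{d}{dt}\|\rho_0^{1/2}v\|_{L^2}^2+C^{-1}\|v\|_{H^1}^2\lesssim\mathcal E,\qquad
\frac{d}{dt}\big(\|\rho_0^{1/2}\vartheta\|_{L^2}^2+\|\xi\|_{H^1}^2\big)\lesssim\mathcal E+\|v\|_{H^1}^2 .
\]
Add a small multiple of the second inequality to the first and apply Gronwall's inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Part (1) follows from Proposition \ref{modes} and Lemma \ref{resolvent}. Part (2) follows from Proposition \ref{nonlin}.

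For part (3), take the solution of part (2). Its mass is $\int\rho_0$. Its momentum $\int\rho_0v$ and angular momentum $\int\rho_0\,\eta\times v$ are conserved by \eqref{Lag} and tend to zero as $t\to-\infty$. So they vanish.

Put $\varepsilon=e^{z_\ell t}$. On $\Gamma$ we have $\eta=\omega+\varepsilon\xi_Y+O(\varepsilon^{3/2})$. Suppose that
\[
\varrho:=\sup_{\omega\in\Gamma}\big||\eta(\omega,t)-y_0|-r_0\big|\le\varepsilon .
\]
The oscillation of $|\omega-y_0|$ on $\Gamma$ equals $2\min\{1,|y_0|\}$, and it is $O(\varepsilon)$. For small $\varepsilon$ this gives $|y_0|\lesssim\varepsilon$. Hence
\[
|\eta-y_0|-r_0=1-r_0-y_0\cdot\omega+\varepsilon Y+O(\varepsilon^{3/2}).
\]
Since $\ell\ge2$, $Y$ is orthogonal to the affine functions on $\Gamma$. Integrating against $Y$ gives $\varrho\gtrsim\varepsilon$ for small $\varepsilon$.

Fix $t_1\le t_0$ so negative that this applies. Then $\Gamma(t_1)$ deviates from every sphere by at least some $\delta_0\in(0,e^{z_\ell t_1})$. Also $E(\xi,\vartheta)(t)\le Ce^{z_\ell t}$ for some $C\ge1$. Given $\delta<\delta_0$, move the origin of time to $z_\ell^{-1}\log(\delta/C)$. This proves (3), with $t_\delta=t_1+z_\ell^{-1}\log(C/\delta)$.
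\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{global}}]
Let $Y$ have degree $\ell\ge2$, and take $\xi=r\phi(r)\,\omega\times\nabla_\Gamma Y$ and $\vartheta=0$. This field is divergence free and tangent to spheres, so $\dot\rho=\dot\theta=\dot p=\dot\psi=0$. The system \eqref{eul} and its boundary conditions reduce to
\[
(r^4\phi_r)_r-(\ell^2+\ell-2)r^2\phi=z\rho_0r^4\phi,\qquad \phi_r(1)=0 .
\]
This is the Euler-Lagrange problem for
\[
-z=\min_{\phi\ne0}\frac{\int_0^1\big(r^4\phi_r^2+(\ell^2+\ell-2)r^2\phi^2\big)dr}{\int_0^1\rho_0r^4\phi^2\,dr}\ge\frac{\ell^2+\ell-2}{\max\rho_0}.
\]
The numerator is equivalent to $\|\xi\|_{H^1}^2$, so the minimum is attained by Rellich's theorem. A minimizer is $C^2$ on $(0,1]$. By Lemma \ref{Euler}, $z$ is an eigenvalue, and $z<-z_*$ for large $\ell$. Proposition \ref{nonlin} gives the required solution. Since $\curl\xi^Y\not\equiv0$, its vorticity does not vanish identically for large $t$. Hence it is not spherically symmetric.
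\end{proof}

\end{document}
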